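\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{que}[thm]{Question}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\rk}{\operatorname{r}}
\newcommand{\rrk}{\operatorname{\tilde r}}
\newcommand{\rb}{\tilde\beta}
\newcommand{\rchi}{\bar\chi}
\newcommand{\dc}{\operatorname{dc}}
\newcommand{\di}{\operatorname{di}}
\newcommand{\fix}{\operatorname{Fix}}
\newcommand{\Ax}{\operatorname{Ax}}
\newcommand{\hull}{\operatorname{Hull}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\Col}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
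\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Degrees of inertia for limit groups]{Degrees of inertia and a uniform Hanna Neumann inequality for limit groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of generators of the intersection of two finitely generated subgroups of a limit group, independently of the ambient group. For hyperbolic limit groups we prove the strengthened Hanna Neumann inequality, up to an absolute constant. For arbitrary limit groups we prove a cubic bound, and show that its order is optimal. This determines how fast the degree of inertia can grow with the rank in both classes. We also give an automorphism of a hyperbolic limit group whose fixed subgroup needs more generators than the group.
\end{abstract}

\maketitle

\section{Introduction}

The rank $\rk(G)$ of a group $G$ is the least size of a generating set, and its reduced rank is $\rrk(G)=\max\{0,\rk(G)-1\}$. In the same way, we put $\rb(G)=\max\{0,\beta_1(G)-1\}$ and $\rchi(G)=\max\{0,-\chi(G)\}$, where $\beta_1$ is the first rational Betti number and $\chi$ is the Euler characteristic. Morphisms act on the right, $g\mapsto g\phi$, while groups act on trees on the left. The notation $H\le_{fg}G$ means that $H$ is a finitely generated subgroup of $G$. The trivial group counts as cyclic.

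Howson~\cite{Ho} proved that the intersection of two finitely generated subgroups of a free group is finitely generated, and Hanna Neumann~\cite{HN} obtained the bound $\rrk(H\cap K)\le 2\rrk(H)\rrk(K)$. The right hand side involves neither the ambient group nor the way in which $H$ and $K$ sit inside it. Comparisons of this kind led Dicks--Ventura~\cite{DV} to the notions of compression and inertia, which were later made quantitative by Roy--Ventura~\cite{RV}:

\begin{dfn}
For $H\le_{fg}G$, the \emph{degree of compression} $\dc_G(H)$ is the supremum of $\rrk(H)/\rrk(K)$ over all $H\le K\le_{fg}G$. The \emph{degree of inertia} $\di_G(H)$ is the supremum of $\rrk(H\cap K)/\rrk(K)$ over all $K\le_{fg}G$ with $H\cap K$ finitely generated. Here $0/0=1$. When $G$ has the Howson property, $H$ is \emph{compressed} if $\dc_G(H)=1$ and \emph{inert} if $\di_G(H)=1$.
\end{dfn}

Free groups, orientable surface groups and the groups $\Z^m\times F_n$ studied in~\cite{RV} are all residually free. By B.~Baumslag~\cite{BB}, a finitely generated residually free group either contains $\Z\times F_2$ or is a \emph{limit group}, i.e., fully residually free. The following is known about these groups.

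\begin{thm}\label{known}
\begin{itemize}
\item[(i)] (Friedman, \cite{Fr}; Mineyev, \cite{Mi}; Antol\'\i n--Jaikin-Zapirain, \cite{AJ}): if $G$ is a free group or a hyperbolic surface group and $H,K\le_{fg}G$, then
$$\sum_{x\in H\backslash G/K}\rrk(H\cap xKx^{-1})\le\rrk(H)\rrk(K);$$
\item[(ii)] (Bestvina--Handel, \cite{BH}; Dicks--Ventura, \cite{DV}; Antol\'\i n--Jaikin-Zapirain, \cite{AJ}): in those groups, fixed subgroups of automorphisms, and even of endomorphisms, are inert;
\item[(iii)] (Jaikin-Zapirain, \cite{Ja}): compressed subgroups of free groups are inert;
\item[(iv)] (Roy--Ventura, \cite{RV}): $\di_{\Z\times F_2}(F_2)=\infty$;
\item[(v)] (Dahmani, \cite{Da}): limit groups have the Howson property;
\item[(vi)] (Fisher--Morales, \cite[Corollary~C]{FM}, after \cite{AJ} and Brown--Kharlampovich, \cite{BK}): if $G$ is a limit group and $H,K\le_{fg}G$, then
$$\sum_{x\in H\backslash G/K}\rchi(H\cap xKx^{-1})\le\rchi(H)\rchi(K).$$
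\end{itemize}
\end{thm}

For free and surface groups the Euler characteristic determines the rank up to one unit. For limit groups it does not bound the rank at all, even in the hyperbolic case, so (vi) does not say how many generators $H\cap K$ needs:

\begin{ex}
Take $k$ pairwise non-conjugate maximal cyclic subgroups of $F_2$. Join two copies of $F_2$ by $k$ edges, each identifying the two copies of one of these subgroups. The fundamental group of this graph of groups is a hyperbolic limit group with $\chi=-2$ and rank at least $k+1$.
\end{ex}

Lazarovich--Munro~\cite{LM} recently bounded $\rk(H\cap K)$ in terms of $\rk(H)$, $\rk(K)$ \emph{and} $G$, for torsion-free locally quasiconvex subgroups of a hyperbolic group $G$. In nonstandard free groups, Miasnikov--Nikolaev~\cite{MN} transfer Hanna Neumann's bound to the nonstandard notion of generation, which is weaker than the ordinary one. We have not found in the literature any bound for $\rk(H\cap K)$ that is valid in all limit groups, or in all hyperbolic ones. Our main result, proved in Section~\ref{hyp}, gives one of the same order as for free groups.

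\begin{thm}\label{mainA}
Let $G$ be a hyperbolic limit group and $H,K\le_{fg}G$. Then
$$\sum_{x\in H\backslash G/K}\rrk(H\cap xKx^{-1})\ \le\ 700\,\rb(H)\,\rchi(K)\ \le\ 700\,\rrk(H)\,\rrk(K).$$
\end{thm}

Note that the middle term is purely homological. In Section~\ref{gen} we drop hyperbolicity. A uniform bound still exists, but it is no longer bilinear.

\begin{thm}\label{mainB}
\begin{itemize}
\item[(i)] If $G$ is a limit group and $H,K\le_{fg}G$, then
$$\rrk(H\cap K)\ \le\ 8100\,\rb(H)^2\,\rb(K)\ \le\ 8100\,\rrk(H)^2\,\rrk(K).$$
\item[(ii)] For all $2\le m\le n$, the limit group $\Z^m*F_2$ has subgroups $H,K$ with $\rk(H)\le 3m$, $\rk(K)\le 3n$ and $\rk(H\cap K)\ge m^2n$.
\end{itemize}
\end{thm}

So, for subgroups of ranks at most $m\le n$, the largest possible rank of an intersection has order $mn$ over all hyperbolic limit groups, and order $m^2n$ over all limit groups.

\begin{cor}\label{cor}
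\begin{itemize}
\item[(i)] A non-cyclic subgroup $H\le_{fg}G$ of a limit group has $\di_G(H)\le 8100\rrk(H)^2$, and $\di_G(H)\le 700\rrk(H)$ if $G$ is hyperbolic. Both exponents are optimal.
\item[(ii)] A finitely generated residually free group is a limit group if and only if all its finitely generated subgroups have finite degree of inertia.
\item[(iii)] The bound in Theorem~\ref{mainB}~(i) holds in every ultrapower of a free group.
\end{itemize}
\end{cor}

We have not optimized the constants, and our method does not answer the following:

\begin{que}
Does the inequality in Theorem~\ref{known}~(i) hold, with constant $1$, in every hyperbolic limit group?
\end{que}

The companion statement, Theorem~\ref{known}~(ii), does not extend. It was known to fail for hyperbolic $3$-manifold groups (Lin--Wang, \cite{LW}). In Section~\ref{fix} we prove:

\begin{thm}\label{mainC}
There are a hyperbolic limit group $G$ with $\rk(G)\le 7$ and an automorphism $\phi$ of $G$ with $\rk(\fix\phi)=8$. In particular, $\dc_G(\fix\phi)>1$.
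\end{thm}

The proof of Theorem~\ref{mainA} goes as follows. A limit group lies in a tower of extensions of centralizers, whose levels are partially ordered by dependence. In Section~\ref{towers} we show that the excess of the rank of a subgroup over its Euler characteristic comes from certain edges in the induced splittings, which we call linked columns. Over an \emph{antichain} of levels, $H$ has $O(\rb(H))$ of them. Each column of $H$ lifts to $H\cap K$ with some multiplicity, and the heart of the paper is Claim~\ref{hard}: along a \emph{chain} of levels these multiplicities add up to $O(\rchi(K))$, apart from lifts that are paid for by $\rchi(H\cap K)$. The claim is proved by combinatorics on words, in an analogue of the Stallings graph of $K$ built in Section~\ref{trees}.

Several ingredients have predecessors. The count in Section~\ref{trees} is modelled on the index of Gaboriau--Levitt~\cite{GL}, and Stallings graphs for limit groups were introduced, for algorithmic purposes, in~\cite{KMRS}. Lemma~\ref{embed} is a version of G.~Baumslag's lemma on large powers~\cite{GB}. For a single level, Claim~\ref{hard} is a coarse relative of the bounds on $w$-cycles in graphs due to Duncan--Howie~\cite{DH}, Helfer--Wise~\cite{HW} and Louder--Wilton~\cite{LoW}. The new point is that a whole chain of levels costs no more than one level does.

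Chains and antichains are combined through the following weighted form of Mirsky's theorem.

\begin{lemma}\label{mirsky}
Let each element $j$ of a finite poset carry two non-negative integers $\lambda_j,\mu_j$. If $\sum\lambda_j\le\Lambda$ over every chain and $\sum\mu_j\le M$ over every antichain, where $\Lambda$ is an integer, then $\sum_j\lambda_j\mu_j\le\Lambda M$.
\end{lemma}

\begin{proof}
Let $\Lambda_j$ be the largest $\lambda$-weight of a chain with top element $j$. For $s=1,\ldots,\Lambda$, the set $\{j\mid\Lambda_j-\lambda_j<s\le\Lambda_j\}$ is an antichain, and $j$ belongs to exactly $\lambda_j$ of these sets.
\end{proof}

\section{Generators for subgroups of limit groups}\label{towers}

We use the following standard facts freely; see~\cite{CG,Se}. Limit groups are torsion-free, commutation is transitive on their non-trivial elements, and their maximal abelian subgroups are malnormal. Their finitely generated subgroups are limit groups and have finite classifying spaces. A limit group is hyperbolic if and only if it does not contain $\Z^2$. A non-trivial limit group has $\beta_1\ge1$ and $\chi\le0$, with $\chi=0$ only if it is abelian~\cite{Ko}.

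By Kharlampovich--Myasnikov~\cite{KM}, every limit group embeds in an iterated extension of centralizers of a finitely generated free group $F$. Performing all the extensions of a given centralizer at once, we may take it to be $L=L_n$, where
$$L_0=F,\qquad L_j=L_{j-1}*_{C_j}B_j,\qquad B_j=C_j\times\Z^{T_j},$$
$T_j$ is a finite non-empty set, and $C_j=\langle c_j\rangle$ is a maximal abelian subgroup of $L_{j-1}$. We fix such an $L$ until the end of Section~\ref{gen}. The centralizer of $c_j$ in $L$ is $B_j$, and the $B_j$ are pairwise non-conjugate. Every non-cyclic abelian subgroup of $L$ is conjugate into one of them.

We define a partial order $\prec$ on the set $[n]=\{1,\ldots,n\}$ of \emph{levels}. An \emph{ideal} is a downward closed subset $I$, and $L_I$ denotes the subgroup generated by $F$ and the $T_i$ with $i\in I$. Suppose that $\prec$ is defined on $[j-1]$. Choose a minimal ideal $I(j)\subseteq[j-1]$ such that $c_j$ is conjugate in $L_{j-1}$ into $L_{I(j)}$. Conjugate $B_j$ so that $c_j\in L_{I(j)}$, and declare that $i\prec j$ if and only if $i\in I(j)$.

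For every ideal $I$, killing the $T_j$ with $j\notin I$ retracts $L$ onto $L_I$. Hence $L_I$ is given by the obvious subpresentation. Suppose that $I\subseteq I'$ are ideals and that $J=I'\setminus I$ is an antichain. Then $L_{I'}$ is the fundamental group of a star of groups, with central group $L_I$, leaf groups $B_j$ and edge groups $C_j$, for $j\in J$. Each of these $C_j$ is maximal abelian in $L_I$. In the Bass--Serre tree, we call the cosets $gL_I$ \emph{central vertices} and the cosets $gB_j$ \emph{abelian vertices}. All edges at an abelian vertex have the same stabilizer, whereas the stabilizers of different edges at a central vertex do not commute.

Let $H\le_{fg}L$. The \emph{$I$-pieces} of $H$ are the groups $H\cap gL_Ig^{-1}$, one for each double coset $HgL_I$. We also put
$$\alpha(H)=\sum_{j}\ \sum_{HgB_j}\rrk(H\cap gB_jg^{-1}).$$

Suppose that $I'=I\cup\{j\}$, and let $P$ be a finitely generated non-cyclic $I'$-piece. Its minimal subtree in the Bass--Serre tree contains every vertex with non-cyclic stabilizer in $P$. The quotient is a finite graph of groups, whose edge groups are cyclic and whose vertex groups $P_v$ are finitely generated. We call a vertex or an edge \emph{trivial} if its group is trivial. Let $\delta(P)$ be the number of trivial edges minus the number of trivial vertices. Trivial vertices have valence at least two, so
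\begin{equation}\label{delta}
\#\{\text{non-trivial vertices incident with a trivial edge}\}\le2\delta(P).
\end{equation}
The additivity of $\chi$ and the Mayer--Vietoris sequence give
\begin{equation}\label{step}
\rchi(P)=\sum_v\rchi(P_v)+\delta(P),\qquad \rb(P)\ge\sum_v\rb(P_v)+\delta(P).
\end{equation}

\begin{lemma}\label{mono}
Let $H\le_{fg}L$ and let $I$ be an ideal. Summing over the $I$-pieces of $H$, we have $\sum\rb(P)\le\rb(H)$ and $\sum\rchi(P)\le\rchi(H)$. Moreover, $\rchi(H)+\alpha(H)\le\rb(H)$.
\end{lemma}

\begin{proof}
Go down from $[n]$ to $I$, removing one maximal element at a time, and apply~\eqref{step}. For the last inequality, go down to $I=\emptyset$. The final pieces are free, so they have $\rb=\rchi$, and each abelian vertex group met on the way has $\rchi=0$ and $\rb=\rrk$.
\end{proof}

\begin{dfn}
A \emph{column} of $H$ of level $j$ is a double coset $HgC_j$ with $H\cap gC_jg^{-1}\ne1$. It is \emph{thick} if $H\cap gL_{j-1}g^{-1}$ is non-cyclic. It is \emph{linked} if it is thick and $HgbC_j$ is thick for some $b\in B_j\setminus C_j$. We write $\Col_j(H)$ for the set of linked columns of level $j$.
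\end{dfn}

In the splitting of $L_j$, a linked column is an edge lying between two vertices with non-cyclic stabilizers. So it belongs to the minimal subtree of a $[j]$-piece, and $\Col_j(H)$ is finite. Note also that, for $M\le H$, if $MgC_j$ is linked then so is $HgC_j$.

\begin{prop}\label{generators}
Every $M\le_{fg}L$ satisfies $\rrk(M)\le\rchi(M)+\alpha(M)+\sum_j|\Col_j(M)|$.
\end{prop}

\begin{proof}
Let $P$ be a non-cyclic $[j]$-piece of $M$, with its graph of groups. The vertex groups and the stable letters generate $P$, so $\rk(P)-1\le\sum_v(\rk(P_v)-1)+\#\text{edges}$. We save one generator for each non-trivial edge that is not linked.

If the edge is thick, it is the only thick edge at its abelian vertex in the tree. The group of that vertex therefore equals the edge group, and its generator is redundant. If the edge is not thick, its central vertex group equals the edge group and meets no other non-trivial edge; the generator of this vertex group is redundant too. We never discard generators of non-cyclic central vertex groups, so these savings are compatible. Hence
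$$\rrk(P)\le\sum_v\rrk(P_v)+\delta(P)+\#\text{linked edges}.$$
Sum over all pieces for $j=n,\ldots,1$ and compare with~\eqref{step}.
\end{proof}

\begin{prop}\label{antichain}
For every $H\le_{fg}L$ and every antichain $J$, we have $\sum_{j\in J}|\Col_j(H)|\le8\rb(H)$.
\end{prop}

\begin{proof}
Let $I=\bigcup_{j\in J}I(j)$, an ideal disjoint from $J$. Among the linked columns $HgC_j$ with $j\in J$, let $s$ be the number of those for which $H\cap gL_Ig^{-1}$ is cyclic, and let $e$ be the number of the others.

We first show that $s\le2\rchi(H)$. Consider the ideals $I_i=I\cup[i]$, for $i=0,\ldots,n$. Given one of the $s$ columns, let $i$ be least such that $P=H\cap gL_{I_i}g^{-1}$ is non-cyclic. By thickness, $1\le i<j$. In the splitting of $P$ at level $i$, the vertex $gL_{I_{i-1}}$ has stabilizer $H\cap gC_jg^{-1}\neq 1$. All its edges are trivial, because $c_j$ commutes with no conjugate of $c_i$. So this vertex lies in the minimal subtree and is counted in~\eqref{delta}. It determines the column, since $C_j$ is maximal abelian in $L_{I_{i-1}}$. By~\eqref{step}, the numbers $\delta(P)$ along the chain of ideals $I_i$ add up to at most $\rchi(H)$. This gives $s\le2\rchi(H)$.

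The other $e$ columns are edges in the quotients of the Bass--Serre tree of the star $L_{I\cup J}$ by the $(I\cup J)$-pieces $P$ of $H$. Let $\Gamma$ be the finite graph that they form. Each $P$ maps onto the fundamental group of its quotient graph, so $-\chi(\Gamma)\le\sum\rb(P)\le\rb(H)$.

The central vertices of $\Gamma$ have non-abelian groups, so there are at most $\rchi(H)$ of them by Lemma~\ref{mono}. At most $\alpha(H)$ abelian vertices have a non-cyclic group. If an abelian vertex of $\Gamma$ has a cyclic group, this group fixes all the edges at the vertex, and so the vertex carries at least two different linked columns. There are thus at most $(e+s)/2$ such vertices. Altogether,
$$e\le\rb(H)+\rchi(H)+\alpha(H)+\tfrac12(e+s)\le2\rb(H)+\tfrac12(e+s),$$
whence $e+s\le4\rb(H)+2s\le8\rb(H)$.
\end{proof}

\section{The tree of a subgroup}\label{trees}

Fix a non-principal ultrafilter on $\mathbb N$. Let $\FF$ and ${}^*\Z$ be the ultrapowers of $F$ and $\Z$, and let $\T$ be the ultrapower of the Cayley tree of $F$. Its vertex set is $\FF$, distances take values in ${}^*\Z$, and $|g|$ is the distance from $1$ to $g$. The group $\FF$ acts freely on the left, preserving the labels of the edges. The path that reads a reduced word $u$ from the vertex $x$ ends at $xu$. By \L o\'s's theorem, the usual facts about words, segments and axes remain true. We write $\lambda\ll\mu$ if $k\lambda<\mu$ for all $k\in\mathbb N$.

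An element $g\ne1$ translates its axis $\Ax(g)$ by an amount $\|g\|$. This line reads the powers of a cyclically reduced word that is not a proper power. We call any such word, read from any vertex and in either direction, a \emph{period} of the line. All periods have the same length $p(g)\le\|g\|$. We shall use three classical facts; see~\cite{Lo} for the last two.
\begin{itemize}
\item[(W1)] If $\Ax(g)$ and $\Ax(h)$ share a segment of length $p(g)+p(h)$, they are equal. They are equal if and only if $g$ and $h$ commute.
\item[(W2)] The rotations of a word that is not a proper power are pairwise different.
\item[(W3)] Let $u$ be a word, over any alphabet, that is not a proper power, and let $a$ be a letter of $u$. Then $u$ has an \emph{unbordered} rotation $v$ ending in $a$, i.e., one in which no proper non-empty prefix is a suffix. (Take the mirror image of a Lyndon word, for an order in which $a$ is least.) Consequently, $v$ is the only word of length strictly between $0$ and $2|v|$ that is both a prefix and a suffix of $v^2$.
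\end{itemize}

\begin{lemma}\label{embed}
There are an embedding $L\le\FF$, extending the inclusion of $F$, and numbers $\nu_j\in{}^*\Z$ such that, with $\ell_j=\Ax(c_j)$:
\begin{itemize}
\item[(i)] $|g|\ll\nu_j\ll\|b\|$ for all $g\in L_{j-1}$ and $b\in B_j\setminus C_j$;
\item[(ii)] every non-trivial abelian subgroup of $L$ has a non-trivial element of least translation length;
\item[(iii)] if $j$ covers $i$ in the order $\prec$, then some translate of $\ell_i$, different from $\ell_j$, shares with $\ell_j$ a segment of length $\nu_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an infinite integer $\nu_1$. Given $\nu_j$, enumerate $T_j=\{t_1,\ldots,t_k\}$, choose integers $\nu_j\ll R_{t_1}\ll\cdots\ll R_{t_k}$, and put $\nu_{j+1}=\nu_jR_{t_k}$. For a point $N$ of the box $\prod_t[R_t,2R_t]$, define a morphism $L\to\FF$ inductively, sending $t\in T_j$ to the $N_t$-th power of the image of $c_j$. We check by induction on $j$ that it is injective on $L_j$. Given injectivity on $L_{j-1}$, property (i) at level $j$ is clear, and the translation amounts order $B_j$ lexicographically. The latter will give (ii).

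Call a distance \emph{$j$-bounded} if it is at most a finite sum of lengths of elements of $L_{j-1}$. To a central vertex $gL_{j-1}$ of the Bass--Serre tree of $L_j$ associate its \emph{region}, the set of vertices of $\T$ at $j$-bounded distance from $g$. To an abelian vertex $gB_j$ associate the line $g\ell_j$. The line of an abelian vertex crosses the regions of all adjacent central vertices, at mutual distances $\gg\nu_j$. The lines of two abelian vertices adjacent to the same central vertex are different. By (W1), their intersection, or the bridge between them, lies inside its region. Therefore:
\begin{itemize}
\item[($\ast$)] following a reduced path of the Bass--Serre tree, alternately along lines and across regions, produces a geodesic of $\T$. In particular, different regions are at distance $\gg\nu_j$, and two lines meet only inside the region of a common neighbour.
\end{itemize}
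Injectivity on $L_j$ follows.

It remains to choose $N$ so that (iii) holds. If $j$ covers $i$, then $I=I(j)\setminus\{i\}$ is an ideal and $L_{I(j)}=L_I*_{C_i}B_i$. The element $c_j$ is not conjugate into $L_I$, by minimality, nor into $B_i$. So it is conjugate to a product $u_1b_1\cdots u_rb_r$ with $r\ge1$, $u_k\in L_I\setminus C_i$ and $b_k\in B_i\setminus C_i$; we read the indices modulo $r$. The lines $u_k^{-1}\ell_i$ and $u_{k+1}\ell_i$ differ from $\ell_i$. They project onto segments $\sigma_k$ and $\sigma_k'$ of $\ell_i$, of length less than $2\|c_i\|$.

These segments do not depend on the coordinates $N_t$ with $t\in T_i$, whereas $b_k$ maps to a power of $c_i$ whose exponent is a non-constant affine function of those coordinates. Since $\nu_i\ll R_t$, the segments $\sigma_k$ and $b_k\sigma_k'$ are at distance at least $\nu_i$ for all but an infinitesimal proportion of the points $N$. Choose $N$ so that this holds for all $k$ and all pairs $i,j$. Then the axis of $u_1b_1\cdots u_rb_r$ runs successively along the lines $u_1b_1\cdots u_k\ell_i$, for a length at least $\nu_i$ on each. This gives (iii).
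\end{proof}

We fix this embedding. A \emph{subtree} is a non-empty convex subset of $\T$, and $\hull$ denotes the convex hull. A vertex of a subtree $Y$ is a \emph{leaf} or a \emph{branch point} if its valence in $Y$ is one or at least three, respectively.

\begin{dfn}
Two edges of a subtree $Y$ lie in the same \emph{gap} if all the vertices between them have valence two in $Y$. A gap is linearly ordered in two ways, giving two \emph{oriented gaps}. An oriented gap is \emph{open} if it has no last edge. If $Y$ is $H$-invariant, a gap is \emph{periodic} if its stabilizer in $H$ is non-trivial.
\end{dfn}

The stabilizer of a gap acts on it by translations, so it is abelian. Gaps play the role of the topological edges of a Stallings graph. Let $o(Y)$ be the number of $H$-orbits of open oriented gaps that are not periodic. When $o(Y)$ and the number of orbits of vertices of valence different from two are finite, we define
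$$\iota(Y)=o(Y)+\sum_{Hy\subseteq Y}(\val(y)-2).$$

\begin{prop}\label{index}
Let $H\le_{fg}L$, let $S$ be a finite non-empty set of vertices of $\T$, and let $Y=\hull(HS)$. Then $\iota(Y)$ is defined and equals $-2\chi(H)$.
\end{prop}

\begin{proof}
\emph{Step 1: the statement does not depend on $S$.} It suffices to compare $Y$ with $Y'=\hull(Y\cup Hz)$, where $z\notin Y$. Let $\sigma$ be the set of edges outside $Y$ on the way from $z$ to $Y$, oriented towards $Y$. Then $Y'$ is obtained from $Y$ by adding the translates of $\sigma$. If $\sigma$ meets $h\sigma$ outside $Y$, with $h\neq1$, then they share a final part. For $e$ in this part, the edges $e$ and $h^{-1}e$ are coherently oriented, so that final part lies on $\Ax(h)$. There are three cases.

(a) \emph{$\sigma$ has a last edge}, ending at $y\in Y$. As the action is free, the translates of $\sigma$ are disjoint. We add an orbit of leaves and raise the valence on $Hy$ by one. If $y$ is interior to a non-periodic gap, this gap is cut in two. Suppose that $y$ is interior to a periodic gap, and let $h$ be an element of least translation length in its stabilizer. The gap is then cut into segments $[y',hy']$ and $h$-invariant gaps. In all cases $o$ and $\iota$ are unchanged.

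(b) \emph{$\sigma$ has no last edge, and no final part of $\sigma$ lies on the axis of an element of $H$.} The translates of $\sigma$ are again disjoint, and the valences in $Y$ are unchanged. We claim that $\sigma$ is a whole gap of $Y'$. Otherwise, some gap $\omega$ of $Y$ contains all the vertices of $Y$ lying beyond one of its edges $e$ in the direction of $z$, and none of these is last. As $Y=\hull(HS)$, infinitely many of them belong to $HS$, so some $h\ne1$ in $H$ stabilizes $\omega$. The intersection of $\Ax(h)$ with the segment from $e$ to $z$ has endpoints, so it includes a final part of $\sigma$, a contradiction. Thus we add one orbit of leaves and one orbit of open oriented gaps, and $\iota$ is unchanged.

(c) \emph{$\sigma$ has no last edge, and a final part of it lies on $\ell=\Ax(h)$, with $h\in H$.} Let $y$ be the projection of $z$ to $\ell$, and suppose first that $z=y$. The subtree $Y$ meets the axis of every non-trivial element of $H$ in an invariant set. So a final part of $\sigma$ lying on $\Ax(h')$ is longer than any standard multiple of $\|h'\|$, and likewise for $h$. By (W1), $\sigma$ can meet $h'\sigma$ only if $\Ax(h')=\ell$. Hence no branch points or leaves appear, and only periodic gaps are created or enlarged. If $z\ne y$, add first $Hy$ in this way and then $Hz$ by case (a).

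\emph{Step 2: induction on the least $j$ with $H\le L_j$.} If $j=0$, take $S=\{1\}$; then $H\backslash Y$ is a finite graph with fundamental group $H$, and the formula is clear. Let $j\ge1$, and let $\mathcal B$ be the hull of the $H$-orbit of the vertex $L_{j-1}$ in the Bass--Serre tree of $L_j$. The quotient $H\backslash\mathcal B$ is finite. Take two points $x^\pm\in\ell_j$ at distance $\nu_j$ from the projection of $1$, one on each side. Let $S$ consist of the points $gx^\pm$, for one edge $gC_j$ in each $H$-orbit of edges of $\mathcal B$.

For a central vertex $v$ of $\mathcal B$, let $Y_v$ be the hull of the points of $HS$ that come from the edges at $v$. By induction and Step~1, $\iota(Y_v)=-2\chi(H_v)$. By ($\ast$), the $Y_v$ are disjoint, and $Y$ is obtained from them by adding portions of the lines $\ell_u$ of the abelian vertices $u$ of $\mathcal B$.

If the edges at $u$ have non-trivial stabilizer in $H$, this stabilizer moves each point of $\ell_u$ a $j$-bounded distance. The parts of $Y\cap\ell_u$ outside the regions then lie in periodic gaps, both before and after the addition, and $\iota$ is not affected.

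Suppose that the edges at $u$ have trivial stabilizers and form $k$ orbits under $H_u$. Each of them gives two leaves of the corresponding $Y_v$, and we join consecutive leaves along $\ell_u$. If $H_u=1$, there are $k-1$ such joins. If $H_u\neq1$, let $h\in H_u$ have least translation length. Every $Y_v$ met by $\ell_u$ then has a successor, so there are $k$ orbits of joins, and any other added edge lies in an $h$-invariant gap. Each orbit of joins removes two orbits of leaves.

Finally, $o(Y)=\sum o(Y_v)$, the sum being over orbits. Indeed, a non-periodic gap of $Y$ contains at most one join from each orbit, so it is a finite concatenation of joins and of non-periodic gaps of the trees $Y_v$. Conversely, an open end of a non-periodic gap of $Y_v$ remains an end of the gap of $Y$ containing it, which is then non-periodic too. Counting orbits, we obtain
$$\iota(Y)=-2\sum_{v\text{ central}}\chi(H_v)+2\,\#\{\text{trivial edges}\}-2\,\#\{\text{trivial abelian vertices}\}=-2\chi(H).\qedhere$$
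\end{proof}

Suppose that $h,h'\in H$ do not commute, and let $y\in\Ax(h)$ be an endpoint of the intersection of their axes, or of the bridge between them. An $H$-invariant subtree meets both axes in invariant sets. Using (W1), we see that it contains $y$ as a branch point. So a non-abelian $H\le_{fg}L$ has a unique minimal invariant subtree $\T_H=\hull(Hy)$, and this has no leaves. For non-abelian $M\le H$ we have $\T_M\subseteq\T_H$.

\begin{cor}\label{gaps}
If $H\le_{fg}L$ is non-abelian, then $\T_H$ has at most $6\rchi(H)$ orbits of non-periodic oriented gaps, and so at most $3\rchi(H)$ orbits of non-periodic gaps.
\end{cor}

\begin{proof}
An oriented gap is either open or is determined by its last edge, which ends at a branch point. A branch point $y$ has $\val(y)\le3(\val(y)-2)$. So the number in question is at most $3\iota(\T_H)$.
\end{proof}

\section{Degree of inertia in hyperbolic limit groups}\label{hyp}

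Write $p_j=p(c_j)$. Let $D_j$ be the set of vertices of $\ell_j$ at $j$-bounded distance from $1$. It is the disjoint union of its \emph{strands}, the hulls of the $C_j$-orbits in $D_j$. The stabilizer of $\ell_j$ in $L$ is $B_j$. By Lemma~\ref{embed}~(i), if $b\in B_j$ and $bD_j$ meets $D_j$, then $b\in C_j$.

\begin{dfn}
A convex subset of a line is \emph{$p$-fine} in a subtree $Y$ if it is contained in $Y$ and no $2p$ consecutive edges of it lie in one gap of $Y$. A column $HgC_j$ of a non-abelian $H\le_{fg}L$ is \emph{tight} if $g\gamma$ is $p_j$-fine in $\T_H$ for some strand $\gamma\subseteq D_j$, and \emph{loose} otherwise. We put
$$\Q_j(H)=\{Hg\in H\backslash L\mid HgC_j\text{ is a tight column}\}.$$
A set $Q\subseteq\Q_j(H)$ is \emph{separated} if $Qb\cap Q=\emptyset$ for all $b\in B_j\setminus C_j$.
\end{dfn}

For non-abelian $M\le H$, if $MgC_j$ is tight then so is $HgC_j$. Loose columns are easy to count.

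\begin{lemma}\label{loose}
A non-abelian $M\le_{fg}L$ has at most $3\rchi(M)$ loose thick columns, of all levels together.
\end{lemma}

\begin{proof}
Let $MgC_j$ be loose and thick, and let $z$ generate $M\cap gC_jg^{-1}$. Some element of $M\cap gL_{j-1}g^{-1}$ does not commute with $z$. Comparing their axes, we find a branch point $y$ of $\T_M$ in $gD_j$. The translate of a strand that contains $y$ is $\hull(\langle z\rangle y)\subseteq\T_M$, and it is not $p_j$-fine. So there is a gap $\omega$ with at least $2p_j$ edges that lies between two consecutive points of $\langle z\rangle y$.

If $1\ne h\in M$ stabilized $\omega$, then $h$ would commute with $z$ by (W1), and $\|h\|<\|z\|$. This would put $h$ in $gC_jg^{-1}$, against the choice of $z$. So $\omega$ is not periodic.

If the same gap arises from $gC_j$ and from $g'C_{j'}$, then $g\ell_j=g'\ell_{j'}$ by (W1). Hence $j=j'$ and $g^{-1}g'\in B_j$. As $gD_j$ meets $g'D_j$, we get $gC_j=g'C_j$. Now apply Corollary~\ref{gaps}.
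\end{proof}

The tight columns are controlled by the following claim. We use it now and prove it afterwards.

\begin{claim}\label{hard}
Let $K\le_{fg}L$ be non-abelian.
\begin{itemize}
\item[(i)] For every $j$, we have $|\Q_j(K)|\le12\rchi(K)$.
\item[(ii)] If $j_1\prec\cdots\prec j_h$ and the sets $Q_i\subseteq\Q_{j_i}(K)$ are separated, then $\sum_i|Q_i|\le84\rchi(K)$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of Theorem~\ref{mainA}]
The second inequality follows from Lemma~\ref{mono}. For the first, embed $G$ in $L$. We may assume that $H$ and $K$ are non-cyclic, hence non-abelian. Let $x$ run over representatives of those double cosets in $H\backslash G/K$ for which $M_x=H\cap xKx^{-1}$ is non-cyclic. Each $M_x$ is finitely generated and non-abelian, and $\alpha(M_x)=0$. Let $\tau$ be the total number of tight linked columns of the groups $M_x$. By Proposition~\ref{generators}, Lemma~\ref{loose} and Theorem~\ref{known}~(vi),
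\begin{equation}\label{reduce}
\sum_x\rrk(M_x)\le4\sum_x\rchi(M_x)+\tau\le4\rchi(H)\rchi(K)+\tau.
\end{equation}

Choose a representative $g$ for each column $HgC_j\in\Col_j(H)$, and put
$$Q(g)=\{Kyg\mid y\in G\}\cap\Q_j(K).$$
A tight linked column of $M_x$ can be written as $M_xhgC_j$, with $h\in H$ and $g$ one of these representatives. Since $x^{-1}M_xx\le K$, the coset $Kx^{-1}hg$ belongs to $Q(g)$. This coset determines $x$ and $M_xh$, and hence the column. So at most $|Q(g)|$ of the $\tau$ columns lie over $HgC_j$.

The set $Q(g)$ is separated. Indeed, if $Kygb=Ky'g$ with $y,y'\in G$ and $b\in B_j\setminus C_j$, then $gbg^{-1}\in G$. This element and $H\cap gC_jg^{-1}\ne1$ generate a copy of $\Z^2$ in $G$, which is impossible.

Let $\lambda_j$ be the largest $|Q(g)|$ at level $j$, or $0$ if $\Col_j(H)$ is empty. By Claim~\ref{hard}~(ii), the $\lambda_j$ add up to at most $84\rchi(K)$ over any chain. By Proposition~\ref{antichain} and Lemma~\ref{mirsky},
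$$\tau\le\sum_j\lambda_j|\Col_j(H)|\le672\,\rb(H)\rchi(K).$$
Together with~\eqref{reduce} and $\rchi(H)\le\rb(H)$, this proves the theorem.
\end{proof}

For the rest of the section, $K\le_{fg}L$ is non-abelian, and gaps and fineness refer to $\T_K$. A gap is \emph{$p$-long} if it contains $2p$ consecutive edges, and \emph{$p$-short} otherwise. Let $n(p,p')$ be the number of $K$-orbits of non-periodic oriented gaps that are $p$-long and $p'$-short. Every gap is regarded as $0$-long.

\begin{dfn}
Let $w$ be a period of one of the lines $\ell_j$. A vertex $x$ is a \emph{$w$-mark} if the segment $[x,xw^7]$ is $|w|$-fine. We write $m(w)$ for the number of $K$-orbits of $w$-marks.
\end{dfn}

A segment of $\T_K$ can leave a gap only at an end of the gap. This gives:

\begin{obs}\label{middle}
If $x$ is a $w$-mark, then every gap containing an edge of $[xw^2,xw^5]$ lies inside $[x,xw^7]$ and is $|w|$-short. \qed
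\end{obs}

We orient such a gap from $x$ towards $xw^7$.

\begin{lemma}\label{bottom}
We have $m(w)\le2n(0,|w|)\le12\rchi(K)$.
\end{lemma}

\begin{proof}
By (W3), there is a vertex $y\in[w^2,w^3)$ from which $\Ax(w)$ reads an unbordered rotation $v$ of $w$. To a mark $x$ assign the oriented gap containing the edge that follows $xy$ on $[x,xw^7]$. It is $|w|$-short.

Suppose that two marks $x_1\ne x_2$ receive the same oriented gap, with $x_1y$ before $x_2y$. The segment $[x_1y,x_2y]$ has length less than $2|w|$ and lies in both $[x_i,x_iw^7]$. Its label is therefore both a prefix and a suffix of $v^2$, so its length is $|w|$. Hence an oriented gap is assigned to at most two marks. The stabilizer of an assigned gap permutes these marks freely and is torsion-free, so it is trivial. The last inequality is Corollary~\ref{gaps}.
\end{proof}

\begin{lemma}\label{tomarks}
Let $w$ be a period of $\ell_j$. To each $Kg\in\Q_j(K)$ one can assign a $w$-mark $q_g$, whose line $q_g\Ax(w)$ has non-trivial stabilizer in $K$, so that the orbits $Kq_g$ are pairwise different. Moreover, if $Kq_gw^\mu=Kq_{g'}$ with $|\mu|p_j\ge\nu_j/2$, then $Kg=Kg'b$ for some $b\in B_j\setminus C_j$.
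\end{lemma}

\begin{proof}
In each strand $\gamma\subseteq D_j$ fix a vertex $x_\gamma$ from which $\ell_j$ reads $w$. For a representative $g$ of a coset in $\Q_j(K)$, choose $\gamma$ with $g\gamma$ fine, and put $q_g=gx_\gamma$. This is a $w$-mark, and its line $g\ell_j$ is stabilized by $K\cap gC_jg^{-1}\ne1$.

Suppose that $kgx_\gamma w^\mu=g'x_{\gamma'}$ with $k\in K$. Then $b=g'^{-1}kg\in L$ sends $x_\gamma w^\mu$ to $x_{\gamma'}$. Since $\ell_j$ reads $w$ from both vertices, $b$ preserves $\ell_j$. So $b\in B_j$ and $Kg=Kg'b$. The translation length of $b$ differs from $|\mu|p_j$ by a $j$-bounded amount. If $\mu=0$, we get $b\in C_j$, then $\gamma=\gamma'$, and finally $b=1$. If $|\mu|p_j\ge\nu_j/2$, we get $b\notin C_j$.
\end{proof}

The next lemma passes marks down one level. A few are lost, and each loss is charged to a gap whose length lies between the two scales. In exchange, every element of a separated set contributes a new mark.

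\begin{lemma}\label{descent}
Suppose that $j'$ covers $j$. Let $w'$ be a period of $\ell_{j'}$, and let $Q\subseteq\Q_j(K)$ be separated. Then $p_j<p_{j'}$, and there is a period $w$ of $\ell_j$ such that
$$m(w)\ \ge\ m(w')+|Q|-14\,n(p_j,p_{j'}).$$
\end{lemma}

\begin{proof}
Put $p=p_j$, $p'=p_{j'}$ and $\nu=\nu_j$, and orient $\Ax(w')$ by $w'$.

\emph{Step 1: choosing a run.} By Lemma~\ref{embed}~(iii), there is a period $v$ of $\ell_j$ such that a segment of $\Ax(w')$ of length $\nu$, but not the whole line, reads a factor of a power of $v$. Call a \emph{run} any maximal segment of $\Ax(w')$, of length at least $p$, that reads such a factor. By (W2), a run is the intersection of $\Ax(w')$ with a translate of $\ell_j$. By (W1), its length is less than $p+p'$. As $p\ll\nu$, it follows that $p\ll p'$.

Call the terminal vertices of the runs \emph{cuts}. A vertex is a cut exactly when the $p$ edges before it read a rotation of $v$ and the next edge is not labelled by the first letter of that rotation. So being a cut depends only on these $p+1$ edges. In particular, no interior vertex of a run at distance at least $p$ from its start is a cut.

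The cuts divide $\Ax(w')$ into \emph{blocks}. Taking the labels of the blocks as letters, one period of the line becomes a cyclic word, which is not a proper power because $w'$ is not. One of its letters ends with a factor of length $\nu-p$ of a power of $v$. By (W3), there is an unbordered rotation $V$ of the cyclic word that ends in this letter. Let $y\in[w'^4,w'^5)$ be the cut from which $V$ is read. Then $y$ is the end of a run $[y^-,y]$ of length at least $\nu-p$. This run and the two edges adjacent to it lie in $[w'^2,w'^5]$.

Let $w$ be the rotation of $v$ read by the last $p$ edges of this run. Put $z=yw^{-7}$, and let $z^-=zw^{-\mu}$ be the first vertex of the run from which it reads $w$. Then $z^-$ is at distance less than $p$ from $y^-$, and $\mu p\ge\nu/2$.

\emph{Step 2: few marks are lost.} For a $w'$-mark $x$, the translated run $[xy^-,xy]$ lies in $\T_K$ and on the line $\ell(x)=xz\Ax(w)$. Call $x$ \emph{good} if $xz$ is a $w$-mark and if, in case $\ell(x)$ has non-trivial stabilizer in $K$, the vertex $xz^-$ is a $w$-mark too.

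If $x$ is not good, then some gap $\omega$ contains a segment $\eta$ of length $2p$ of one of the following kinds:
\begin{itemize}
\item[(a)] $\eta\subseteq[xz,xy]$, and $\omega$ contains the edge that follows $xy$;
\item[(b)] $\eta\subseteq[xz,xy]$, and $\omega$ does not contain that edge;
\item[(c)] $\eta\subseteq[xz^-,xz^-w^7]$, and $\ell(x)$ has non-trivial stabilizer in $K$.
\end{itemize}
The gap $\omega$ is $p$-long. By Observation~\ref{middle}, it is $p'$-short and lies in $[x,xw'^7]$. We fix the oriented gap $\omega$ and count the $w'$-marks related to it in each of the three ways.

(a) Let $x_1\ne x_2$ be two such marks, with $x_1y$ before $x_2y$. The gap contains the segment that starts $p$ edges before $x_1y$ and ends one edge after $x_2y$. So the lines $x_1\Ax(w')$ and $x_2\Ax(w')$ have the same cuts in $[x_1y,x_2y]$. This segment has length less than $2p'$, and its sequence of blocks is both a prefix and a suffix of $V^2$. By (W3), its length is $p'$. So there are at most two such marks.

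(b) Let $x_1,x_2$ be two such marks, with segments $\eta_1,\eta_2$, where $\eta_2$ does not start before $\eta_1$. The gap ends at or before both $x_1y$ and $x_2y$, so $\eta_2$ lies in both runs. By (W2), the vertices $x_1y$ and $x_2y$ lie on the same line, at a distance that is a multiple of $p$. Both come after $\eta_2$ and are within $5p$ of its end. So there are at most six such marks.

(c) Here $\T_K\cap\ell(x)$ is invariant under a non-trivial translation, so it continues on both sides of $xy^-$. The edge of $[x,xw'^7]$ that precedes $xy^-$ is not on $\ell(x)$. Hence $xy^-$ is a branch point, and $\omega$ starts at or after it. Also, $\eta$ starts at distance less than $6p$ from $xy^-$. Given two such marks, the earlier of their segments $\eta_i$ lies in both runs. As in (b), the vertices $x_1y^-$ and $x_2y^-$ are at a distance that is a multiple of $p$, and this distance is less than $6p$. So there are at most six such marks.

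In total, $\omega$ is related to at most $14$ marks. As in Lemma~\ref{bottom}, this forces its stabilizer to be trivial. So at most $14\,n(p,p')$ orbits of $w'$-marks fail to be good. Hence
$$\Sigma=\{Kxz\mid x\text{ is a good $w'$-mark}\}$$
is a finite set of orbits of $w$-marks, with $|\Sigma|\ge m(w')-14\,n(p,p')$.

\emph{Step 3: $|Q|$ marks are gained.} Take the $w$-marks $q_g$, for $Kg\in Q$, given by Lemma~\ref{tomarks}. Since $Q$ is separated and $\mu p\ge\nu/2$, the orbits $Kq_gw^{-k\mu}$, for $Kg\in Q$ and $k\in\{0,1,2,\ldots\}$, are pairwise different. For each $g$, let $k$ be least such that $Kq_gw^{-k\mu}\notin\Sigma$.

We check that $q_gw^{-k\mu}$ is a $w$-mark. This is clear if $k=0$. If $k>0$, then $q_gw^{-(k-1)\mu}=xz$ for some good $x$. The line $\ell(x)=q_g\Ax(w)$ has non-trivial stabilizer, so $xz^-=q_gw^{-k\mu}$ is a $w$-mark. We have found $|Q|$ orbits of $w$-marks outside $\Sigma$, as required.
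\end{proof}

\begin{proof}[Proof of Claim~\ref{hard}]
Part (i) follows from Lemmas~\ref{tomarks} and~\ref{bottom}. For (ii), insert further levels, with $Q_i=\emptyset$, so that each $j_{i+1}$ covers $j_i$. Let $w_h$ be any period of $\ell_{j_h}$; then $m(w_h)\ge|Q_h|$ by Lemma~\ref{tomarks}. Apply Lemma~\ref{descent} repeatedly to obtain periods $w_{h-1},\ldots,w_1$. Together with Lemma~\ref{bottom}, this gives
$$\sum_{i=1}^h|Q_i|\ \le\ 2\,n(0,p_{j_1})+14\sum_{i=1}^{h-1}n(p_{j_i},p_{j_{i+1}}).$$
Since $p_{j_1}<\cdots<p_{j_h}$, no gap is counted in two terms on the right. By Corollary~\ref{gaps}, the right hand side is at most $14\cdot6\,\rchi(K)$.
\end{proof}

\section{Degree of inertia in arbitrary limit groups}\label{gen}

Without hyperbolicity, the sets $Q(g)$ need not be separated, and abelian subgroups contribute to the rank. Each of these effects costs one more factor $\rb(H)$.

\begin{lemma}\label{abelian}
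If $M\le H$ are finitely generated non-abelian subgroups of $L$, then $\alpha(M)\le15\,\rchi(M)\,\alpha(H)$.
\end{lemma}

\begin{proof}
It suffices to show that, for each $j$, at most $15\rchi(M)$ orbits of lines $g\ell_j$, $g\in L$, have a non-trivial stabilizer in $M$. Indeed, each such orbit contributes to $\alpha(M)$ at most the largest of the numbers $\rrk(H\cap gB_jg^{-1})$.

Fix a period $w$ of $\ell_j$, and let $1\neq h\in M$ stabilize $g\ell_j$. As $M$ is non-abelian, this line contains a branch point $y$ of $\T_M$, and $\hull(\langle h\rangle y)\subseteq\T_M$. Let $x$ be a vertex within distance $p_j$ of $y$ from which the line reads $w$. Either $x$ is a $w$-mark for $M$, or $[x,xw^7]$ has $2p_j$ consecutive edges in one gap $\omega$.

In the second case, $\omega$ lies on the line, between two points of $\langle h\rangle y$. By (W1), a non-trivial element stabilizing $\omega$ would translate this line, by at least $p_j$. Then $y$ would be interior to $\omega$, which is absurd. So $\omega$ is not periodic. The mark, or the gap, determines the line. Lemma~\ref{bottom} and Corollary~\ref{gaps} now bound the number of orbits by $12\rchi(M)+3\rchi(M)$.
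\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}]
\emph{(i).} Embed $G$ in $L$ and put $M=H\cap K$. If $M$ is cyclic, there is nothing to prove. If $M$ is abelian and non-cyclic, then $\rrk(M)\le\alpha(H)\le\rb(H)$ and $1\le\alpha(K)\le\rb(K)$. So assume that $M$ is non-abelian.

Let $J$ be the set of levels at which $H$ has a tight column, and choose one, $Hg_jC_j$, for each $j\in J$. The group $H\cap g_jB_jg_j^{-1}$ is non-cyclic for at most $\alpha(H)$ levels. For the other levels it lies in $g_jC_jg_j^{-1}$, so $\{Hg_j\}$ is separated. By Claim~\ref{hard}~(ii) applied to $H$, a chain in $J$ has at most $84\rchi(H)+\alpha(H)\le84\rb(H)$ elements. Proposition~\ref{antichain} and Lemma~\ref{mirsky} give
$$\sum_{j\in J}|\Col_j(H)|\le672\,\rb(H)^2.$$

Every tight linked column of $M$ lies over one of these columns $HgC_j$, and so has the form $MhgC_j$ with $h\in H$. It is determined by $Khg\in\Q_j(K)$. By Claim~\ref{hard}~(i), $M$ has at most $8064\,\rb(H)^2\rchi(K)$ tight linked columns. Proposition~\ref{generators} and Lemmas~\ref{loose} and~\ref{abelian} now yield
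$$\rrk(M)\le\big(4+15\,\alpha(H)\big)\rchi(M)+8064\,\rb(H)^2\rchi(K).$$
We conclude by Theorem~\ref{known}~(vi) and Lemma~\ref{mono}.

\emph{(ii).} Let $G=B*\langle s,s'\rangle$, where $B$ is free abelian on $t,t_2,\ldots,t_m$, and put $B_0=\langle t^{mn},t_2,\ldots,t_m\rangle$. For $0\le i<m$ and $0\le k<n$, write $i^+=i+1\bmod m$ and $k^+=k+1\bmod n$. Define
$$H=\langle B_0,\ t^is\,t^{-i^+},\ t^is't^{-i}\ (0\le i<m)\rangle,\qquad
K=\langle B_0,\ t^{km}s\,t^{-km},\ t^{km}s't^{-k^+m}\ (0\le k<n)\rangle.$$
Then $\rk(H)\le3m$ and $\rk(K)\le m+2n\le3n$. The element $g_{ik}=s^is'^k$ satisfies $Hg_{ik}=Ht^i$ and $Kg_{ik}=Kt^{km}$. Hence $H\cap K$ contains $g_{ik}B_0g_{ik}^{-1}\simeq\Z^m$.

We check that the $mn$ double cosets $(H\cap K)g_{ik}B$ are different. Consider two right actions of $G$ on $\Z/mn\Z$. In both, $t$ adds $1$ and $t_2,\ldots,t_m$ act trivially. In the first, $s$ is the cycle $(0,1,\ldots,m-1)$ and $s'$ is trivial. In the second, $s$ is trivial and $s'$ is the cycle $(0,m,\ldots,(n-1)m)$. In the product action, $H\cap K$ fixes $(0,0)$, and $g_{ik}$ sends this point to $(i,km)$. The differences $i-km$ are pairwise different modulo $mn$, so these points lie in different $B$-orbits.

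By Kurosh's theorem, $H\cap K$ is a free product in which at least $mn$ factors are isomorphic to $\Z^m$. Hence its rank is at least $m^2n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The bounds in (i) are Theorems~\ref{mainA} and~\ref{mainB}~(i). A subgroup $H$ of finite index in $F_2$ has $\di_{F_2}(H)\ge\rrk(H)$. Theorem~\ref{mainB}~(ii), with $n=m$, gives a subgroup of rank at most $3m$ and degree of inertia at least $m^2/3$. So the exponents are optimal.

For (ii), a finitely generated residually free group that is not a limit group contains $\Z\times F_2$, and Theorem~\ref{known}~(iv) applies. For (iii), two finitely generated subgroups of an ultrapower of a free group generate a limit group.
\end{proof}

\section{Degree of compression of fixed subgroups}\label{fix}

\begin{proof}[Proof of Theorem~\ref{mainC}]
Let $E=\langle a,b\rangle$ and $D=\langle c,d\rangle$ be free of rank two, and put $w=ba\cdot b^2ab^{-2}$ and $v=[c,d]$. Denoting second copies by primes, form
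$$A=E*_{w=w'}E',\qquad B=D*_{v=v'}D',\qquad G_0=A*_{a=v}B,\qquad G=G_0*\langle t\rangle.$$

The subgroup $F=E*_{a=v}D$ is free on $b,c,d$. In it, $w$ and $v$ generate non-conjugate maximal cyclic subgroups, and $G_0=E'*_wF*_vD'$. This splitting has a malnormal family of edge groups in each vertex group, so $G_0$ contains no $\Z^2$. Extend the centralizers of $w$ and $v$ in $F$ by letters $t_1$ and $t_2$. By Britton's lemma, $G_0$ embeds in the resulting group as $\langle F,\ t_1Et_1^{-1},\ t_2Dt_2^{-1}\rangle$. Hence $G_0$ and $G$ are hyperbolic limit groups.

The subgroup of $G_0$ generated by $E'$, $D$ and $b^2D'b^{-2}$ contains $w$, $a$ and $b^2ab^{-2}$. It therefore contains $b$, and so it is all of $G_0$. Thus $\rk(G_0)\le6$ and $\rk(G)\le7$.

On the other hand, $B$ is the surface group of genus two, so $\rk(B)=4$. Sending $a$ to a transposition and $b$ to a $3$-cycle maps $E$ onto $S_3$ and kills $w$. So $A$ maps onto $S_3*S_3$, and $\rk(A)=4$ by Grushko's theorem.

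Put $u=tvt^{-1}$. The group $G$ is the HNN extension of $P=A*tBt^{-1}$ with relation $tat^{-1}=u$, and $\rk(P)=8$. Let $\phi$ be the automorphism of $G$ that fixes $P$ pointwise and sends $t$ to $ta=ut$. We show that $\fix\phi=P$.

Suppose that $g=p_0t^{\epsilon_1}p_1\cdots t^{\epsilon_k}p_k$ is reduced and fixed, with $k\ge1$. Say that $\epsilon_1=1$; the other case is symmetric, exchanging $a$ and $u^{-1}$. Cancel $p_0t$ from both sides of $g=g\phi$. If $k=1$, we get $p_1=ap_1$, which is false. If $k\ge2$, Britton's lemma shows that $p_1^{-1}ap_1$ lies in $\langle u\rangle$ when $\epsilon_2=1$, and in $\langle a\rangle$ when $\epsilon_2=-1$. The first is impossible, because $a$ and $u$ lie in different free factors of $P$. The subgroups $\langle a\rangle$ and $\langle u\rangle$ are maximal abelian in the limit group $P$, hence malnormal. So the second forces $p_1\in\langle a\rangle$, and the expression for $g$ was not reduced. Therefore $\fix\phi=P$, and $\dc_G(\fix\phi)\ge7/6$.
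\end{proof}

\end{document}
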